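\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{gscon}{Zariski dense orbit Conjecture in positive characteristic}
\numberwithin{equation}{section}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trd}{tr.d.}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Zariski dense orbits in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zariski dense orbit conjecture in positive characteristic for all dominant rational self-maps of surfaces and all cohomologically hyperbolic maps, provided that the transcendence degree of the base field over $\F_p$ is at least the dimension. The Frobenius shows that this bound is optimal. For separable maps of large topological degree, such as separable polarized endomorphisms, transcendence degree two suffices in every dimension, and one suffices if the map is defined over a finite field. The proofs are global. We also disprove the local conjecture that Xie proposed as a substitute for $p$-adic interpolation.
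\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\bk$ is an algebraically closed field of characteristic $p>0$. Set $\F:=\overline{\F_p}$ and $e:=\trd_{\F}\bk$. We consider a dominant rational self-map $f$ of a variety $X$ of dimension $d\geq 2$ over $\bk$.

Over a countable field, it is hard to find even one point whose orbit is Zariski dense. The main tool in characteristic zero is the $p$-adic interpolation of orbits \cite{Am,X2}. In characteristic $p$ this tool is missing, and the Frobenius is a new obstruction. In \cite{X1}, Xie conjectured a local substitute for interpolation and treated some cases with heights. We show that the substitute fails, and we construct dense orbits by a global method.

\subsection{Zariski dense orbit conjecture}
As in \cite{X1}, $(X,f)$ has the \emph{ZDO property} if $f$ has a nonconstant invariant rational function, or if some point of $X(\bk)$ has a well-defined and Zariski dense orbit. The Frobenius of $\mathbb P^d$ does not have this property when $e<d$. Ghioca and Saleh \cite[Conjecture 1.2]{GS1} predicted that it accounts for all failures; see also \cite[Section 1.6]{X2}.

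\begin{gscon}
Assume that $e\geq 1$. Then either $(X,f)$ has the ZDO property, or an iterate of $f$ is semiconjugate, by a dominant rational map, to a Frobenius endomorphism of a variety of dimension $>e$ defined over a finite field.
\end{gscon}

In particular, the ZDO property should always hold when $e\geq d$. The conjecture is known for uncountable $\bk$ \cite{BGR}, and more generally when $\bk$ has transcendence degree at least $d$ \emph{over a field of definition of $f$} \cite[Proposition 1.7]{X1}. It is also known for endomorphisms of split semiabelian varieties and of powers of $\mathbb G_a$ defined over $\F$ \cite{GS1,GS2}, for automorphisms of projective surfaces, and for endomorphisms of smooth projective varieties whose first dynamical degree exceeds the others \cite[Theorems 1.10 and 1.11]{X1}. See \cite{X2,JXZ,MW,MX} for results in characteristic zero.

Let $\la_0(f),\dots,\la_d(f)$ be the dynamical degrees of $f$, and set
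$$\nu(f):=\#\{1\leq i\leq d \mid \la_i(f)=\la_{i-1}(f)\}.$$
The map $f$ is \emph{cohomologically hyperbolic} if $\nu(f)=0$. Our first result puts no condition on the field of definition, the indeterminacy locus or the separability of $f$.

\begin{thm}\label{thmmain}
Assume that $e\geq d$.
\begin{enumerate}
\item[(i)] Some point of $X(\bk)$ has a well-defined orbit whose Zariski closure has codimension at most $\nu(f)$. In particular, every cohomologically hyperbolic map has a Zariski dense orbit.
\item[(ii)] If $\nu(f)\leq 1$, then $(X,f)$ has the ZDO property.
\item[(iii)] If $X$ is a surface, then $(X,f)$ has the ZDO property.
\end{enumerate}
\end{thm}

For separable maps of large topological degree, the required transcendence degree is independent of the dimension.

\begin{thm}\label{thmsep}
Assume that $f$ is separable and $\la_d(f)>\la_{d-1}(f)$. If $e\geq 2$, or if $e\geq 1$ and $(X,f)$ is defined over $\F$, then $f$ has a Zariski dense orbit in $X(\bk)$.
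\end{thm}

A polarized endomorphism has $\la_i(f)=q^i$ for some $q\geq2$. So we obtain the following analogue of Zhang's conjecture \cite{Zh}.

\begin{cor}
Let $f$ be an endomorphism of a projective variety with $f^*H\simeq H^{\otimes q}$, where $H$ is ample and $q\geq 2$. Then $f$ has a Zariski dense orbit if $e\geq d$. If $f$ is separable, for instance if $p\nmid q$, then $e\geq 2$ suffices.
\end{cor}

Over $\F$ we can treat arbitrary maps one step below the bound of \cite[Proposition 1.7]{X1}. Here the Frobenius alternative does occur.

\begin{thm}\label{thmconst}
The conjecture holds if $(X,f)$ is defined over $\F$ and $e\geq d-1$.
\end{thm}

The hypotheses of Theorems \ref{thmmain} and \ref{thmsep} on dynamical degrees are birational invariants. Hence, when $e\geq 2$, the orbit can be found in any given dense open subset. We do not prove the full conjecture. For surfaces, the case that remains is that of $e=1$ and maps not defined over $\F$.

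\subsection{Orbits of subvarieties over $\F$}
Every closed point over $\F$ has a finite orbit, so we iterate subvarieties instead. An irreducible subvariety \emph{has a dense orbit} if the orbit of its generic point is well defined and Zariski dense. The theorems above rest on the following two results.

\begin{thm}\label{thmcurve}
Let $\bk=\F$. If $f$ is separable and $\la_d(f)>\la_{d-1}(f)$, then some curve in $X$ has a dense orbit.
\end{thm}

\begin{thm}\label{thmhyp}
Let $\bk=\F$, and assume that no prime divisor of $X$ has a dense orbit. Then there are $n\geq1$, $q\in\{1,p,p^2,\dots\}$ and algebraically independent $g_1,\dots,g_d\in\F(X)$ such that $g_i\circ f^n=g_i^q$. If $q>1$, the differential of $f^d$ vanishes identically.
\end{thm}

For Theorem \ref{thmcurve}, we take a curve with very positive normal bundle and show that the positivity survives along a backward orbit. The normalized degree tends to zero along this orbit, which is impossible inside a fixed proper subvariety. The use of normal bundles to control covers goes back to Nori \cite{No}. Reduction to periodic points over $\F$ comes from \cite{Fa,Am}, and its combination with semicontinuity of dynamical degrees from \cite{X3}.

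\subsection{Periodic points on the disc}
Conjecture 1.1 of \cite{X1} asserts that an analytic automorphism of $\F[[t]]^r$ of infinite order, congruent to the identity modulo $t$, cannot have a $t$-adically dense set of periodic points. Related positive results for generic germs in one variable are in \cite{LR}.

\begin{thm}\label{thmdisc}
There is an analytic automorphism $f\in x+t\,\F_p[[t]]\langle x\rangle$ of the closed unit disc, of infinite order, for which every point of the disc that is algebraic over $\F_p(t)$ is periodic.
\end{thm}

Since $\F[t]$ is dense in $\F[[t]]$, the product $f\times\dots\times f$ disproves the conjecture for every $p$ and $r$.

\subsection{Notation and Terminology}
\begin{itemize}
\item Varieties are integral.
\item A self-map $f$ of a variety over $k$ is \emph{separable} if $k(X)/f^*k(X)$ is. Its differential is $Df$, and its field of invariant functions is $k(X)^f$.
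\item $R\langle x\rangle$ is the $t$-adic completion of $R[x]$.
\end{itemize}

\section{Dynamical degrees and invariant subvarieties}
\subsection{The dynamical degrees}
Take a projective model of $X$ with an ample divisor $H$, and let $\pi_1,\pi_2$ be the projections from the graph of $f^n$. Then
$$\la_i(f):=\lim_{n\to\infty}(\pi_2^*H^i\cdot\pi_1^*H^{d-i})^{1/n}.$$
These numbers are birational invariants and form a log-concave sequence \cite{Da,Tr}. Thus $\la_d(f)>\la_{d-1}(f)$ implies $\nu(f)=0$. We use two further facts, both valid in any characteristic.

Let $\pi:X\dashrightarrow Y$ be dominant with $\pi\circ f=\pi$, and set $c:=\dim Y$. By the product formula \cite{Da,Tr}, there are relative degrees $\la_j(f|\pi)$, $0\leq j\leq d-c$, with
$\la_i(f)=\max\{\la_j(f|\pi)\mid i-c\leq j\leq i\}$.
So $c+1$ consecutive dynamical degrees coincide, and
\begin{equation}\label{eqnu}
\trd_{\bk}\bk(X)^f\leq\nu(f).
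\end{equation}

\begin{thm}[{\cite[Theorem 1.8]{X3}}]\label{thmlsc}
Consider a flat projective family of geometrically integral varieties over an integral noetherian scheme $B$, with a rational self-map over $B$ that induces a dominant map $f_b$ on each fiber. Then $b\mapsto\la_i(f_b)$ is lower semicontinuous for the Zariski topology.
\end{thm}

In particular, if $f$ is the generic member and $\epsilon>0$, then $\la_i(f)-\epsilon<\la_i(f_b)\leq\la_i(f)$ on a dense open subset of $B$.

\subsection{Charts and backward orbits}
A \emph{chart} for $f$ is a pair of smooth dense open subsets $U,W\subseteq X$ such that $f$ restricts to a finite flat morphism $U\to W$, which factors as a finite radicial surjection $U\to U'$ followed by a finite \'etale morphism $U'\to W$. Charts exist inside any dense open subset: take for $U'$ a model of the separable closure of $f^*\bk(X)$ in $\bk(X)$, and shrink $W$.

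If $\bk=\F$, every chart has a \emph{good periodic point}, that is, a periodic closed point whose orbit lies in $U$. Indeed, by Hrushovski's theorem \cite{Hr}, some closed point has its whole orbit in $U$ (see \cite{Fa} and \cite[Proposition 4.1]{X1}), and this orbit is finite. If a scheme point specializes to a good periodic point, its orbit is well defined and lies in $U\cap W$.

\begin{lem}\label{lemback}
Let $\bk=\F$, let $y$ be a good periodic point of period $N$, and set $\phi:=f^N$. Let $\xi\in X$ specialize to $y$, and let $Z$ be the reduced closure of $\{\phi^n(\xi)\mid n\geq1\}$. Then there are points $\xi_n\in Z$, $n\in\Z$, specializing to $y$, with $\xi_0=\xi$ and $\phi(\xi_n)=\xi_{n+1}$. If $f$ is separable, then $\phi^{-1}(Z)=Z$ as schemes near $y$.
\end{lem}
\begin{proof}
The map $\phi$ induces a homeomorphism $\hat\phi$ of the noetherian space $\Spec\hat\sO_{X,y}$. Choose $\hat\xi$ above $\xi$, and let $T$ be the closure of $\{\hat\phi^n(\hat\xi)\mid n\geq1\}$. The chain $T\supseteq\hat\phi(T)\supseteq\cdots$ is stationary, so $\hat\phi(T)=T$. Let $\xi_n$ be the image of $\hat\phi^n(\hat\xi)\in T$.

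If $f$ is separable, $\phi^*$ is an automorphism of $\hat\sO_{X,y}$ that maps the ideal of $Z$ into itself. By noetherianity it maps this ideal onto itself. The last assertion follows by faithful flatness.
\end{proof}

\subsection{Base change}
The next lemma is a variant of \cite[Lemma 4.5]{X1}. Its proof is a standard argument of difference algebra.

\begin{lem}\label{lembase}
Let $\bk=\F$, $L:=\F(X)$, and let $\kappa$ be a field containing $\F$. Let $x\in X(\kappa)$ have a well-defined orbit whose image in $X$ is dense. Let $I\subseteq\Lambda:=L\otimes_\F\kappa$ be the ideal of the closure of this orbit in $X_\kappa$. Then $I\neq\Lambda$, $f^*(I)\Lambda=I$, and the minimal primes of $I$ have height at most $\trd_\F L^f$.

In particular, if $L^f=\F$, the orbit is dense in $X_\kappa$.
\end{lem}
\begin{proof}
Density in $X$ gives $I\neq\Lambda$, and invariance of the orbit closure gives $f^*I\subseteq I$. An $\F$-basis of $\kappa$ is an $L$-basis of $\Lambda$ fixed by $f^*$. The $L$-space $I$ is spanned by its elements $u$ of minimal nonempty support having one coordinate equal to $1$. For such $u$, the element $f^*u-u\in I$ has smaller support, so it is zero. Thus $I$ is generated by elements of $\Lambda_0:=L^f\otimes_\F\kappa$, and $f^*(I)\Lambda=I$.

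Both $\Lambda_0$ and $\Lambda$ are noetherian domains. A minimal prime of $I$ is minimal over the extension of its contraction to $\Lambda_0$. So its height is at most $\dim\Lambda_0\leq\trd_\F L^f$.
\end{proof}

\subsection{Invariant divisors}
Fix a chart and $\theta\geq1$. A Weil $\R$-divisor $D$ is \emph{$\theta$-invariant} if $(f|_U)^*(D|_W)=\theta D|_U$. The following is a twisted form of the Darboux--Jouanolou argument used in \cite{Ca,BRS}.

\begin{lem}\label{lemdiv}
Let $X$ be normal and quasi-projective over $\F$, and assume that $q:=\theta^n$ is an integer for some $n\geq1$. Let $D_1,D_2,\dots$ be infinitely many linearly independent $\theta$-invariant divisors. Then there is $g\in\F(X)^\times$ with $g\circ f^n=g^q$ that has a zero or a pole along a component of some $D_i$.
\end{lem}
\begin{proof}
The space $\mathrm{Cl}(X)\otimes\R$ has finite dimension. Indeed, it is a quotient of $\mathrm{Pic}(X')\otimes\R$ for a smooth projective alteration $X'$ of a compactification of $X$, and $\mathrm{Pic}^0(X')(\F)$ is torsion. The space $\sO(U)^\times\otimes\R$ also has finite dimension, since $\sO(U)^\times/\F^\times$ is finitely generated and $\F^\times$ is torsion.

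Let $M\subseteq\F(X)^\times\otimes\R$ consist of the elements whose divisor lies in the span of the $D_i$. Then $\dv(M)$ has infinite dimension. In additive notation, $f^*-\theta$ maps $M$ into $\sO(U)^\times\otimes\R$. So it kills some $h\in M$ with $\dv(h)\neq0$. Then $(f^n)^*-q$ kills $h$. Since $\R$ is flat over $\Z$, $h$ is a real linear combination of functions $g$ with $g\circ f^n=g^q$. One of them has a zero or a pole along a component of $\dv(h)$.
\end{proof}

\section{Proof of Theorem \ref{thmcurve}}
We pass to a normal projective model, still denoted by $X$, with a very ample divisor $H$. We will also replace $f$ by an iterate $f^m$. This is harmless, because the chart below can be taken inside the open set where the first $m$ iterates of the original map are defined on the original variety.

\subsection{Two inequalities}
Siu's inequality says that, for nef divisors $A_1,A_2$ with $(A_1^d)>d(A_1^{d-1}\cdot A_2)$, the difference $A_1-A_2$ is big. It holds in any characteristic; see \cite[Theorem 2.2.15]{La} and \cite{Da}. We use it as in \cite{MW,X3}.

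Let $\Gamma$ be the graph of $f$, with projections $\pi_1,\pi_2$. Since $\la_d(f)>\la_{d-1}(f)$, after replacing $f$ by an iterate, $\pi_2^*H-2\pi_1^*H$ is big. Let $G$ be an effective divisor equivalent to a positive multiple of it.

Let $E_i$ be $\pi_i^*\Omega_X$ modulo torsion. As $f$ is separable, pullback of forms identifies the generic fibers of $E_2$ and $E_1$. Hence $E_1(-A)\subseteq E_2$ for some effective Cartier divisor $A$ on $\Gamma$. Fix an integer $c\geq1$ such that $c(\pi_1^*H+\pi_2^*H)-A$ is ample. Choose a chart such that $\pi_1^{-1}(U)$ is disjoint from $G$ and $A$.

Let $\gamma:C\to X$ be a morphism from a smooth projective curve whose image meets the smooth locus. Set $\deg\gamma:=\deg\gamma^*H$, and let $E_\gamma$ be $\gamma^*\Omega_X$ modulo torsion. For a nonzero rational section $\omega$ of $E_\gamma$, let $\ell(\gamma,\omega)$ be the degree of the saturated line subbundle that it spans.

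If $\gamma(C)$ meets $U$, then $\gamma$ lifts to $\tilde\gamma:C\to\Gamma$, with image contained in neither $G$ nor $A$. From $\deg\tilde\gamma^*G\geq0$ we get
\begin{equation}\label{eqdeg}
\deg(f\circ\gamma)\geq2\deg\gamma.
\end{equation}
We also have $E_\gamma(-\tilde\gamma^*A)\subseteq E_{f\circ\gamma}$ and $\deg\tilde\gamma^*A\leq 2c\deg(f\circ\gamma)$. So every nonzero rational section $\omega$ of $E_{f\circ\gamma}$ satisfies
\begin{equation}\label{eqell}
\ell(f\circ\gamma,\omega)\geq\ell(\gamma,f^*\omega)-2c\deg(f\circ\gamma).
\end{equation}

\subsection{Conclusion}
Let $y$ be a good periodic point of period $N$, set $\phi:=f^N$, and fix an integer $a>4c$. Intersect $d-1$ general members of $|aH|$ through $y$, and let $S$ be the component through $y$. By Bertini's theorem and normality, $S$ is a smooth curve contained in the smooth locus of $X$. Its conormal bundle is $\sO_S(-aH)^{\oplus(d-1)}$.

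Apply Lemma \ref{lemback} to the generic point $\xi$ of $S$. We claim that $Z=X$. Assume not, and choose $a_Z$ such that the ideal sheaf of $Z$ is generated by sections of $a_ZH$. The scheme $Z$ is smooth at some $\xi_n$, because these points are dense in it. Since $\phi:Z\to Z$ is \'etale near $y$, $Z$ is smooth at every $\xi_n$. Moreover $\phi^*$ identifies the conormal spaces of $Z$ at consecutive points, after extension of scalars.

Fix $n\geq1$ and set $m:=nN$. Let $\gamma_m:C\to X$ be the normalization of the curve $\overline{\{\xi_{-n}\}}$, and set $\gamma_j:=f^{m-j}\circ\gamma_m$ for $0\leq j\leq m$. All these curves meet $U$, and $\gamma_0(C)=S$. By \eqref{eqdeg}, $\deg\gamma_j\leq2^{-j}\deg\gamma_0$.

Some section $P$ of $a_ZH$ vanishing on $Z$ has nonzero differential at $\xi_{-n}$. This differential is a global section of $\Omega_X(a_ZH)|_Z$. It gives a rational section $\omega'$ of $E_{\gamma_m}$, conormal to $Z$, with
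$$\ell(\gamma_m,\omega')\geq-a_Z\deg\gamma_m.$$
Write $\omega'=(f^m)^*\omega$. Then $\omega$ is conormal to $Z$, hence to $S$. So it spans a line subbundle of $\gamma_0^*\sO(-aH)^{\oplus(d-1)}$, and $\ell(\gamma_0,\omega)\leq-a\deg\gamma_0$. On the other hand, \eqref{eqell} gives
$$\ell(\gamma_0,\omega)\geq-a_Z\deg\gamma_m-2c\sum_{j=0}^{m-1}\deg\gamma_j\geq-(2^{-m}a_Z+4c)\deg\gamma_0.$$
Thus $a\leq2^{-nN}a_Z+4c$ for every $n$. This contradicts $a>4c$. \qed

\section{Proof of Theorem \ref{thmhyp}}
Choose a chart inside $X$, and then pass to a normal projective model containing $U$ and $W$, shrinking the chart if necessary. Set $L:=\F(X)$ and fix a good periodic point $y$.

\emph{Every prime divisor through $y$ is periodic.} Indeed, apply Lemma \ref{lemback} to its generic point $\xi$. By assumption $Z\neq X$. All $\xi_n$ have codimension one, so they are generic points of $Z$. Hence the points $\xi_n$, $n\geq1$, form a finite set, and their closure contains $\xi$. So $\xi$ is one of them.

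\subsection{Reduce to the purely inseparable case}
Fix a smooth projective curve $C$ of genus at least $2$, defined over $\F_p$.

\begin{lem}\label{lemrigid}
Let $M$ be a finite extension of $\F(C^{r})$, $r\geq1$. For every $\F$-endomorphism $\sigma$ of $M$, the extension $M/\sigma M$ is purely inseparable.
\end{lem}
\begin{proof}
By the theorem of de Franchis, only finitely many $\F$-embeddings $\F(C)\to M$ have image not contained in $M^p$. (See \cite{Sa} for curves; the general case follows by restriction to a generic linear curve section.) All other embeddings are obtained from these by Frobenius. So the relative algebraic closures in $M$ of the images of all embeddings form a finite set $\Sigma$.

Distinct members of $\Sigma$ are algebraically independent. Hence the map that sends $E\in\Sigma$ to the relative algebraic closure of $\sigma E$ is a permutation of $\Sigma$. After replacing $\sigma$ by a power, $\sigma E\subseteq E$ for all $E\in\Sigma$. Each $E$ has genus at least $2$, so $E/\sigma E$ is purely inseparable by the Hurwitz formula. The same then holds for the compositum $M_0$ of the members of $\Sigma$. Since $M/M_0$ is finite,
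$[M:\sigma M]_{\rm sep}=[M_0:\sigma M_0]_{\rm sep}=1$.
\end{proof}

Embed $P:=X\times C^{d-1}$ in a projective space and choose $o\in P$ above $y$. The quadrics through $o$ embed $P\setminus\{o\}$. Let $\tilde S\subseteq P$ be the reduced intersection of $d$ general such quadrics. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, both $\tilde S$ and its preimage in $U'\times C^{d-1}$ are irreducible of dimension $d-1\geq1$. Also $\tilde S$ contains $o$, and it meets every fiber of $P\to C^{d-1}$.

The pairs of distinct points of $P\setminus\{o\}$ with the same image in $X$ form a family of dimension $3d-2$. Each pair imposes $2d$ independent conditions on the quadrics. So the pairs contained in $\tilde S$ form a family of dimension at most $d-2$, and $\tilde S\to X$ is generically injective.

The image $S$ of $\tilde S$ is therefore a prime divisor through $y$, and $\F(\tilde S)/\F(S)$ is purely inseparable. So $\F(S)$ contains a Frobenius power of $\F(C^{d-1})$, and Lemma \ref{lemrigid} applies to $\F(S)$.

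The preimage of $S$ in $U'$ is irreducible. Hence the generic point of $S$ has a single preimage in $U$, and the residue extension has separable degree $\deg(U'/W)$. This preimage belongs to the cycle of $S$. Lemma \ref{lemrigid}, applied to the return map of $S$, gives $\deg(U'/W)=1$. So $f|_U$ is radicial.

\subsection{Multiplicities}
Let $\fm$ be the maximal ideal of $\sO_{X,y}$. Each $g\in\fm\setminus\fm^2$ is a local equation of a prime divisor $S_0$. Let $S_0,\dots,S_{l-1}$ be its cycle, with indices modulo $l$. Since $f|_U$ is radicial, $(f|_U)^*S_{i+1}=m_iS_i|_U$, where $m_i$ is a power of $p$. Set
$$\theta(g):=(m_0\cdots m_{l-1})^{1/l}.$$
Choose $c_i>0$ with $m_ic_{i+1}=\theta(g)c_i$. Then $D_g:=\sum c_iS_i$ is $\theta(g)$-invariant. For sufficiently divisible $r$, the function $g\circ f^r$ is a unit times $g^{\theta(g)^r}$ in $\sO_{X,y}$. Therefore
\begin{equation}\label{eqord}
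\ord_y(g\circ f^r)=\theta(g)^r.
\end{equation}

Take local parameters $z_1,\dots,z_d$ at $y$, ordered so that $\theta:=\theta(z_1)$ is the least of the $\theta(z_i)$. Then $(f^r)^*\fm\subseteq\fm^{\theta^r}$ for sufficiently divisible $r$. By \eqref{eqord},
\begin{equation}\label{eqtheta}
\theta(z_1+h)=\theta\quad\text{for every }h\in\fm^2.
\end{equation}

\subsection{Conclusion}
Choose $n$ such that $q:=\theta^n$ is a power of $p$. The set
$$E:=\{g\in L\mid g\circ f^n=g^q\}$$
is a subfield with $f^*E\subseteq E$. We claim that $L$ is algebraic over $\F(E)$.

Assume not. There is $h\in z_2^2+z_1^2\sO_{X,y}$ such that $z_1/h$ is transcendental over $\F(E)$, since otherwise all of $z_1\sO_{X,y}$ would be algebraic. For $c\in\F$, let $T_c$ be the prime divisor with local equation $z_1-ch$. As $z_1\nmid h$, the function $z_1/h$ restricts to the constant $c$ on $T_c$. In particular the $T_c$ are distinct.

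Let $\pi:X\dashrightarrow Y$ correspond to $\F(E)\subseteq L$. The map $(\pi,z_1/h):X\dashrightarrow Y\times\mathbb A^1$ is dominant, hence flat on a dense open set. So all but finitely many $T_c$ dominate $Y$. For these $c$, no element of $E^\times$ has a zero or a pole along $T_c$. Since $f^*E\subseteq E$, the same holds along every member of the cycle of $T_c$. By \eqref{eqtheta}, the corresponding divisors $D_{z_1-ch}$ are $\theta$-invariant, and they involve infinitely many different cycles. This contradicts Lemma \ref{lemdiv} and proves the claim.

So $E$ contains a transcendence basis $g_1,\dots,g_d$ of $L/\F$. Assume that $q>1$, and set $L_0:=\F(g_1,\dots,g_d)$. The field $(f^{nj})^*L$ has degree $[L:L_0]$ over $L_0^{q^j}\subseteq L^{q^j}$. An element of $L\setminus L^p$ has degree $q^j$ over $L^{q^j}$. Hence $(f^{nj})^*L\subseteq L^p$ for large $j$.

The $L$-spans of $(f^i)^*\Omega_{L/\F}$ thus decrease to zero. This sequence is stationary as soon as two consecutive terms agree, so it vanishes at $i=d$. \qed

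\section{Zariski dense orbit conjecture}
\subsection{Models}\label{ssmodel}
If $e$ is infinite, we replace $\bk$ by an algebraically closed field of definition of finite transcendence degree at least $d$. So assume that $1\leq e<\infty$. After shrinking $X$, assume that it is smooth and affine.

Fix a chart. Choose a finitely generated extension $K$ of $\F$, with $\overline K=\bk$, over which everything is defined. Spread out to a smooth affine morphism $\sX\to B$ with geometrically integral fibers, where $B$ is a smooth affine variety over $\F$ with function field $K$. After shrinking $B$, the chart extends to a chart $F:\sU\to\sW$ over $B$, with $\sU$ and $\sW$ dense in every fiber.

Write $(X_b,f_b)$ for the fiber at $b\in B(\F)$. Using Theorem \ref{thmlsc}, we shrink $B$ further so that, for all $b$:
\begin{itemize}
\item every strict inequality between dynamical degrees of $f$ holds for $f_b$; in particular $\nu(f_b)\leq\nu(f)$;
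\item $f_b$ is separable if $f$ is, and $D(f_b^d)\neq0$ if $D(f^d)\neq0$.
\end{itemize}

\begin{lem}\label{leminv}
Assume that, for every proper closed $T\subseteq X$, there is a nonzero effective $1$-invariant divisor on $X$ with no component in $T$. Then $\bk(X)^f\neq\bk$.
\end{lem}
\begin{proof}
Each such divisor is defined over a finite extension of $K$. Push it forward to the generic fiber of $\sX\to B$ and take the closure. By flat base change, the result is a horizontal $1$-invariant divisor for $F$. Enlarging $T$ successively, we get infinitely many of them with no common components. Lemma \ref{lemdiv} gives an $F$-invariant function with a horizontal zero or pole. It is nonconstant on $X$.
\end{proof}

\subsection{Lifting orbits}
\begin{pro}\label{prolift}
Assume that, for every $b\in B(\F)$, there is a scheme point of $X_b$ of dimension at most $e-1$ whose orbit lies in $\sU$ and is dense in $X_b$. Then some orbit in $X(\bk)$ has closure of codimension at most $\nu(f)$. If $\nu(f)\leq1$, then $(X,f)$ has the ZDO property.
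\end{pro}
\begin{proof}
Let $T\subseteq X$ be a proper closed subset. Enlarge it so that it is defined over $K$, and choose $b$ such that its closure in $\sX$ does not contain $X_b$.

Extend the discrete valuation $\ord_b$ of $K$ to $\bk$. The valuation ring is henselian, and its residue field is algebraically closed of transcendence degree $e-1$ over $\F$. So the given point of $X_b$ defines a point over this residue field, which lifts by smoothness. The lift is defined over a finite extension $K'/K$.

We obtain a discrete valuation ring $R$ of $K'$, with uniformizer $\varpi$ and residue field $\kappa$, and a point $x\in\sX(R)$. Its reduction $\bar x\in X_b(\kappa)$ satisfies the hypothesis of Lemma \ref{lembase}. The orbit of $x$ lies in $\sU(R)$ and reduces to that of $\bar x$.

Let $V\subseteq\sX_R$ be the reduced closure of the orbit of $x$. It is flat over $R$, and its special fiber contains the orbit closure of $\bar x$. By Lemma \ref{lembase} and \eqref{eqnu}, the latter has codimension at most $\nu(f_b)\leq\nu(f)$ in $(X_b)_\kappa$. This proves the first assertion.

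Now assume that $\nu(f)\leq1$ and that $f$ has no dense orbit. The ideal $I$ of Lemma \ref{lembase} is then nonzero. Its minimal primes are points $w_1,\dots,w_s$ of codimension one in $(X_b)_\kappa$, lying over the generic point of $X_b$. The equality $f_b^*(I)\Lambda=I$ shows that $\{w_i\}$ is its own preimage under $F:\sU_R\to\sW_R$. It also shows that $f_b$ permutes the $w_i$ with ramification index one.

Let $A$ be the semilocal ring of $\sX_R$ at the $w_i$. It is regular of dimension two, hence factorial. The trace of $V$ on $\Spec A$ contains the $w_i$, is a proper subset, and has no component in $\{\varpi=0\}$. So it is defined by one squarefree nonunit $g$ prime to $\varpi$. Invariance of $V$ gives $F^*g=ug$ with $u\in A$. Modulo $\varpi$, we have
$$\sum_i\ord_{w_i}(f_b^*\bar g)=\sum_i\ord_{w_i}(\bar g).$$
Hence $u$ is a unit.

Let $D$ be the divisor on $X_{K'}$ whose components correspond to the prime factors of $g$. Since $F:\sU_R\to\sW_R$ is finite, going-up shows that $F^{-1}(\Spec A)=\Spec A$. So the equality $F^*g=ug$ says that $D$ is $1$-invariant. No component of $D$ lies in $T$, because each specializes to some $w_i$. We conclude by Lemma \ref{leminv}.
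\end{proof}

\subsection{The case of a nilpotent differential}
\begin{pro}\label{pronil}
If $e\geq d$ and $D(f^d)=0$, then $f$ has a Zariski dense orbit.
\end{pro}
\begin{proof}
Let $y\in\sX(\F)$ be a good periodic point of $F$, of period $N$, and set $\phi:=F^N$. The images of $D\phi^n$ in $T_y\sX$ decrease to a subspace $Q$ that surjects onto the tangent space of $B$. So $Q$ has codimension at most $d\leq e$. A general subspace $Q'\subseteq T_y\sX$ of dimension $e$ therefore satisfies $Q+Q'=T_y\sX$, and it maps isomorphically to the tangent space of $B$.

Choose $g_1,\dots,g_d\in\sO_{\sX,y}$ vanishing at $y$ whose differentials cut out $Q'$. For every $n\geq0$, the functions $g_i\circ\phi^n$ have independent differentials at $y$. So they generate a prime ideal $\mathfrak p_n$ of height $d$. The point $\xi:=\mathfrak p_0$ is a closed point of the generic fiber of $\sX\to B$. Apply Lemma \ref{lemback} to it. The point $\xi_{-n}$ has codimension $d$ and maps to $\xi$, so $\xi_{-n}=\mathfrak p_n$.

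Let $P\in\sO(\sX)$ vanish on $Z$. Then $P\in\mathfrak p_{dn}$ for all $n$. Pick $x_n\in X(\bk)$ above $\xi_{-dn}$. Since $D(f^d)=0$, pullback by $f^d$ at least doubles orders of vanishing at closed points of $X$. Hence the $g_i\circ\phi^{dn}$, and therefore $P$, vanish to order at least $2^n$ at $x_n$.

A nonzero function on a smooth variety has bounded order of vanishing, so $P=0$. Thus $Z=\sX$, and the orbit of $x_0$ is dense in $X$.
\end{proof}

\subsection{Surfaces with zero entropy}
\begin{pro}\label{prozero}
If $d=2$ and $\nu(f)=2$, then $(X,f)$ has the ZDO property.
\end{pro}
\begin{proof}
Here $f$ is birational with $\la_1(f)=1$. By \cite{Gi,DF} (see \cite{BC} for arbitrary characteristic), either $f$ preserves a fibration over a curve, or an iterate of $f$ is birationally conjugate to an element of $\mathrm{Aut}^0(X')$ for a projective surface $X'$.

Assume that $\bk(X)^f=\bk$. In the first case, the automorphism of the base has infinite order, so it has finitely many periodic points. In the second case, the iterate generates a dense subgroup of an algebraic group of positive dimension, whose identity component fixes all periodic points. In both cases we may choose the chart so that $U$ contains no periodic orbit.

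Let $T\subseteq X$ be a proper closed subset. By \cite[Proposition 4.1]{X1}, some orbit lies in $U\setminus T$. It is infinite. If it is not dense, the one-dimensional components of its closure are permuted by the isomorphism $U\to W$. Their sum is a $1$-invariant divisor with no component in $T$. By Lemma \ref{leminv}, this cannot happen for every $T$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thmmain}]
If $\nu(f)=d$, then (i) only asks for a well-defined orbit, which exists by \cite[Proposition 4.1]{X1}. Part (ii) is then empty, and (iii) is Proposition \ref{prozero}. So assume that $\nu(f)<d$, in which case (iii) follows from (ii). By Proposition \ref{pronil}, we may also assume that $D(f^d)\neq0$.

Apply Theorem \ref{thmhyp} to the rational self-map induced by $f_b$ on $\sU\cap X_b$. Its conclusion fails for $q=1$, by \eqref{eqnu} and $\nu(f_b^n)=\nu(f_b)<d$. It fails for $q>1$, because $D(f_b^d)\neq0$. So some prime divisor has a dense orbit. Since $d-1\leq e-1$, Proposition \ref{prolift} gives (i) and (ii).
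\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsep}]
We have $\nu(f)=0$. If $e\geq2$, apply Theorem \ref{thmcurve} to each $f_b$ on $\sU\cap X_b$, and then Proposition \ref{prolift}.

If $(X,f)$ is defined over $\F$, Theorem \ref{thmcurve} gives a curve $S$ over $\F$ with a dense orbit. An embedding $\F(S)\subseteq\bk$ defines a point of $X(\bk)$. Its orbit is dense by \eqref{eqnu} and Lemma \ref{lembase}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmconst}]
Assume that $\bk(X)^f=\bk$. If $e\geq d$, apply Lemma \ref{lembase} to an embedding $\F(X)\subseteq\bk$. Now let $e=d-1$. If a prime divisor $S$ over $\F$ has a dense orbit, apply Lemma \ref{lembase} to an embedding $\F(S)\subseteq\bk$.

Otherwise Theorem \ref{thmhyp} applies, and $q>1$ because no iterate of $f$ has a nonconstant invariant function. Then $(g_1,\dots,g_d)$ semiconjugates $f^n$ to the $q$-Frobenius of $\mathbb A^d$, and $d>e$.
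\end{proof}

\section{Proof of Theorem \ref{thmdisc}}
We obtain $f$ as a limit of automorphisms of finite order, in the spirit of Anosov and Katok \cite{AK}. Set
$$R:=\F_p[[t]],\qquad A:=R\langle x\rangle,\qquad B:=R\langle x^p\rangle.$$
Then $A=\bigoplus_{i<p}Bx^i$ and $A^p\subseteq B$. So every $R$-automorphism of $A$ preserves $B$.

\subsection{Raising the order}
The next lemma uses the classical Artin--Schreier construction of cyclic $p$-extensions to deform the inseparable extension $A/B$.

\begin{lem}\label{lemorder}
Let $\sigma$ be an $R$-automorphism of $A$ of order $q=p^n$, and let $\delta\in tB$ be nonzero and $\sigma$-invariant. Then there is an $R$-automorphism $\sigma'$ of $A$ of order $pq$ with $\sigma'(x)\equiv\sigma(x)\bmod\delta A$.
\end{lem}
\begin{proof}
Let $L$ and $M$ be the fraction fields of $A$ and $B$. Since $L^p\subseteq M$, $\sigma$ has order $q$ on $M$. So $[L^\sigma:M^\sigma]=p$, and $L=M(y)$ for some $y\in L^\sigma$. Choose $c\in M$ with $\sum_{i<q}\sigma^ic=1$. Then $c^p-c$ has trace zero, so $c^p-c=\sigma b-b$ for some $b\in M$.

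With an indeterminate $s$, set
$$\mathcal L:=M[s][w]/(w^p-s^{p-1}w-y^p-s^pb).$$
The formulas $\tau|_M=\sigma$, $\tau s=s$ and $\tau w=w+sc$ define an automorphism of $\mathcal L$, with $\tau^qw=w+s$. At $s=0$ we recover $(L,\sigma)$, by sending $w$ to $y$.

Write $x=\sum_{i<p}\alpha_iy^i$ with $\alpha_i\in M$, and set $z:=\sum_{i<p}\alpha_iw^i$. The elements $1,z,\dots,z^{p-1}$ form a basis at $s=0$. So they form a basis of $\mathcal L$ after inverting a polynomial $\Delta\in1+sM[s]$. Write $\sigma x=\sum_{i<p}a_ix^i$ with $a_i\in B$. Then
\begin{equation}\label{eqdef}
z^p=x^p+\sum_{i<p}\frac{\beta_i}{\Delta}z^i,\qquad
\tau z=\sum_{i<p}\Big(a_i+\frac{\gamma_i}{\Delta}\Big)z^i,
\end{equation}
with $\beta_i,\gamma_i\in sM[s]$.

Let $\epsilon_0\in B\setminus\{0\}$ be a common denominator for the coefficients of $\Delta,\beta_i,\gamma_i$. Specialize $s$ to
$$\epsilon:=\delta\prod_{i<q}\sigma^i\epsilon_0\in B^\sigma\setminus\{0\}.$$
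Then $\beta_i(\epsilon),\gamma_i(\epsilon)\in\delta B$ and $\Delta(\epsilon)\in1+\delta B\subseteq B^\times$. By \eqref{eqdef}, $A':=\bigoplus_{i<p}Bz^i$ is a $\tau$-stable subring of $\mathcal L/(s-\epsilon)$, which it spans over $M$. Since $\tau^qw=w+\epsilon$, the order of $\tau$ on $A'$ is exactly $pq$. Also by \eqref{eqdef}, $z\mapsto x$ defines a $B$-algebra isomorphism $\rho:A'/\delta A'\to A/\delta A$ that carries $\tau$ to $\sigma$.

The ring $A'$ is $t$-adically complete and has no $t$-torsion. Let $\iota:A\to A'$ be the $R$-algebra map with $\iota(x)=z$. The composite $A\to A'/\delta A'\xrightarrow{\rho}A/\delta A$ sends $x$ to $x$. As $A/\delta A$ is $t$-adically separated, it is the natural projection. Since $t\mid\delta$, the map $\iota$ is an isomorphism modulo $t$, hence an isomorphism. Take $\sigma':=\iota^{-1}\tau\iota$.
\end{proof}

\subsection{Conclusion}
Enumerate the nonzero elements of $\F_p[t][x]$ as $P_0,P_1,\dots$. Start with $\sigma_0=\mathrm{id}$ and $\delta_{-1}=1$. Given $\sigma_n$ of order $p^n$, choose $m_n>n$ such that $\sigma_n^j(x)\not\equiv x\bmod t^{m_n}$ for $0<j<p^n$. Set
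$$\delta_n:=\prod_{i<p^n}\sigma_n^i(t^{m_n}\delta_{n-1}P_n)^p\in tB,$$
and let $\sigma_{n+1}$ be given by Lemma \ref{lemorder} for $(\sigma_n,\delta_n)$.

The series $f_n:=\sigma_n(x)$ converge to some $f\in x+tA$, which defines an automorphism of the disc. Ideals of $A$ are closed, so $f\equiv f_n\bmod\delta_nA$ for every $n$. For $0<j<p^n$, the $j$-th iterates satisfy $f^j\equiv f_n^j\not\equiv x\bmod t^{m_n}$. Thus $f$ has infinite order.

The zero set of $\delta_n$ in the disc is invariant under $f_n$, and $f=f_n$ on it. So $f^{p^n}$ fixes it pointwise. It contains all roots of $P_n$ in the disc. \qed

\end{document}
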